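# A short proof of the Algom–Shmerkin projection theorem

Claude

*Autonomous unpublished manuscript*

**Abstract.** Algom and Shmerkin proved that an orthogonal projection preserves the dimension of a self-similar measure if its orbit under the rotation group contains the osculating spaces of a non-degenerate curve. Their proof rests on a restricted projection theorem obtained by Fourier decoupling. We give a short, self-contained proof whose deepest input is Birkhoff's ergodic theorem. The same argument shows that every projection of a self-similar measure is exact dimensional, and gives a formula for its dimension.

## 1. Introduction

Let $f_i(x)=r_ih_ix+z_i$, $1\le i\le m$, be similarities of $\mathbb R^d$, with $0<r_i<1$ and $h_i\in O(d)$. Given a positive probability vector $p$, let $\nu=\sum_i p_i\,f_i\nu$ be the self-similar measure and $K$ its support. No separation condition is assumed. Let $G$ be the closed group generated by the $h_i$, and $G^\circ$ its identity component.

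For a probability measure $\mu$, write $\dim\mu$ for the essential infimum of its lower local dimension, and $\overline{\dim}\,\mu$ for the essential supremum of its upper local dimension. The measure is *exact dimensional* if the two agree.

**Theorem 1** (Algom–Shmerkin [AS, Theorem 1.2]). *Let $\pi$ be the orthogonal projection onto a $k$-dimensional subspace $V$. Suppose there is a smooth curve $\gamma$ in $\mathbb R^d$, defined on an open interval, such that for every $\theta$*

$$\operatorname{span}\{\gamma'(\theta),\dots,\gamma^{(d)}(\theta)\}=\mathbb R^d,\qquad V_\theta:=\operatorname{span}\{\gamma'(\theta),\dots,\gamma^{(k)}(\theta)\}\in G\cdot V.$$

*Then $\pi\nu$ is exact dimensional and $\dim\pi\nu=\min\{k,\dim\nu\}$.*

### Previous work

Peres and Shmerkin [PS] proved dimension preservation for planar self-similar sets with an irrational rotation. Hochman and Shmerkin [HS] proved it for strongly separated self-similar measures when $G$ acts transitively on $k$-planes, and Falconer and Jin [FJ] removed the separation condition. More recent papers treat absolute continuity of projections [ARW, JS] and projections of self-affine measures [Aff]. None of these results is used below.

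The only proof of Theorem 1 known to us is that of [AS]. It combines:

- a version for measures of the restricted projection theorem of Gan, Guo and Wang [GGW], which depends on Bourgain–Demeter–Guth decoupling [BDG];
- the local entropy averages of [HS], with Parry's ergodicity criterion for compact group extensions;
- the Feng–Hu theorem [FH] that $\nu$ is exact dimensional.

### What is new

Our proof replaces all three ingredients. It uses no Fourier analysis and no projection theorem, not even Marstrand's. Apart from textbook material, everything is proved here. The curve enters only at the end, through a Wronskian. What the argument proves before that point is the following statement, which to our knowledge is new.

Throughout, $P_W$ denotes the orthogonal projection with **kernel** $W$.

**Theorem 2.** *For every self-similar measure $\nu$ and every orthogonal projection $\pi$, the measure $\pi\nu$ is exact dimensional, and*

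$$\dim\pi\nu=\min_U\big(\dim P_U\nu+\dim\pi U\big),$$

*where $U$ ranges over the $G^\circ$-invariant linear subspaces of $\mathbb R^d$.*

This also settles two questions raised in [AS]; see the end of Section 5.

The main idea is as follows. If a typical projection loses dimension, then typical pairs of points share a fibre. A rotation by a small angle $t$ pulls their images apart by about $tv$, for some vector $v$. But a small rotation barely changes a Haar-random element of $G$. So at small scales the projected measure is nearly invariant under translation along $v$, and this direction contributes a full unit of dimension.

**Sources of ideas.** The quantity $\phi$ below is the projection entropy of [FH], averaged over $G$ as in [FJ]. The dimension statements in Proposition 4 are essentially known ([FJ, Theorem 3.1], [AS, Theorem 4.1]). We prove them by a likelihood-ratio argument of a kind standard in information theory, related to the semicontinuity of conditional entropy used in [F]. Lemma 5 is in the spirit of the drift arguments of homogeneous dynamics [BQ], graininess in the Kakeya problem [KLT], and Hochman's saturated subspaces [H].

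## 2. Preliminaries

We use the standard identities [Fa, Chapter 10]

$$\dim\mu=\inf\{\dim_H E:\mu(E)>0\},\qquad \overline{\dim}\,\mu=\inf\{\dim_P E:\mu(E)=1\},$$

where $\dim_H$ and $\dim_P$ are Hausdorff and packing dimension. For any linear map $\pi$ and subspace $U$, the second identity gives

$$\overline{\dim}\,\pi\mu\le\overline{\dim}\,P_U\mu+\dim\pi U.\tag{1}$$

Indeed, if $E$ carries $P_U\mu$, then $\pi\mu$ is carried by $\pi E+\pi U$, a Lipschitz image of $E\times\pi U$.

Let $\Omega=\{1,\dots,m\}^{\mathbb N}$, with shift $\sigma$ and measure $\mathbb P=p^{\mathbb N}$. For a finite word $u$, let $[u]$ be its cylinder, and let $f_u,r_u,h_u,p_u$ be the usual compositions and products. Write $\omega|n$ for the first $n$ letters of $\omega$. The point $X(\omega)=\lim_n f_{\omega|n}(0)$ has law $\nu$.

For $0<r<1$, let $\mathcal C(r)$ be the finite set of words $u$ such that $r_u\le r$, but no proper prefix of $u$ has this property. Their cylinders partition $\Omega$, and $r\min_i r_i\le r_u\le r$ for $u\in\mathcal C(r)$.

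Let $\lambda$ be the Haar probability measure on $G$. The measure $M=\lambda\times\mathbb P$ is preserved by
$$F(g,\omega)=(gh_{\omega_1},\sigma\omega).$$
The following lemma is classical.

**Lemma 3.** *The map $F$ is ergodic. If $\varphi$ is continuous on $G\times\Omega$, then for a.e. $\omega$ the averages $\frac1n\sum_{j<n}\varphi(F^j(g,\omega))$ converge to $\int\varphi\,dM$ uniformly in $g$.*

*Proof.* Let $\varphi\in L^2(M)$ be invariant, and put $\bar\varphi(g)=\int\varphi(g,\cdot)\,d\mathbb P$. The conditional expectation of $\varphi=\varphi\circ F^n$ given $(g,\omega|n)$ is $\bar\varphi(gh_{\omega|n})$, which has norm $\|\bar\varphi\|_2$. Letting $n\to\infty$ gives $\|\varphi\|_2=\|\bar\varphi\|_2$, so $\varphi=\bar\varphi$. Thus $\bar\varphi\in L^2(G)$ is invariant under right translation by each $h_i$, hence by $G$, and is constant.

For continuous $\varphi$ the averages are equicontinuous in $g$, since right translations are isometries of $G$. By Birkhoff and Fubini, for a.e. $\omega$ they converge to $\int\varphi\,dM$ on a dense set of $g$. Hence they converge uniformly. ∎

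## 3. Entropy and dimension

Fix a subspace $W$. Put $Y(g,\omega)=P_WgX(\omega)$, and let $\mu_g=P_Wg\nu$ be the law of $Y(g,\cdot)$. Self-similarity says that

$$Y(g,u\omega)=S_{g,u}\big(Y(gh_u,\omega)\big),\qquad\text{where } S_{g,u}(y)=r_uy+P_Wgf_u(0).\tag{2}$$

Let $q_i(g,y)$ be the conditional $M$-probability that $\omega_1=i$, given $g$ and $Y=y$. With $\chi=-\sum_ip_i\log r_i$ and $H$ denoting Shannon entropy, define

$$\phi(W)=\frac{H(\omega_1)-H(\omega_1\mid g,Y)}{\chi}=\frac1\chi\int\log\frac{q_{\omega_1}(g,Y)}{p_{\omega_1}}\,dM\ \ge 0.$$

**Proposition 4.**

(a) *For every real $s<\phi(W)$ and every $\eta>0$, there are $C>0$ and a Borel set $\Omega_0$ with $\mathbb P(\Omega_0)>1-\eta$ such that*

$$\mathbb P\{\omega\in\Omega_0:|Y(g,\omega)-y|\le r\}\le Cr^s\qquad\text{for all } g\in G,\ y\in W^\perp,\ 0<r<1.$$

*In particular, $\dim\mu_g\ge\phi(W)$ for every $g$.*

(b) *For a.e. $g$, we have $\overline{\dim}\,\mu_g\le\phi(W)$.*

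*Proof.* Let $\psi=(\psi_1,\dots,\psi_m)$ be any probability vector depending measurably on $(g,y)\in G\times W^\perp$. Extend it to words by

$$\psi_\emptyset=1,\qquad \psi_{ui}(g,y)=\psi_u(g,y)\,\psi_i(gh_u,S_{g,u}^{-1}y).$$

Since $\sum_i\psi_{ui}=\psi_u$, for all $g,y,r$ we have

$$\sum_{u\in\mathcal C(r)}\psi_u(g,y)=1.\tag{3}$$

Put $L_\psi=\log\big(\psi_{\omega_1}(g,Y)/p_{\omega_1}\big)$. By (2),

$$\log\frac{\psi_{\omega|n}(g,Y(g,\omega))}{p_{\omega|n}}=\sum_{j<n}L_\psi(F^j(g,\omega)).\tag{4}$$

**(a)** Since $\int L_q\,dM>s\chi$, we can choose $\psi$ with every $\log\psi_i$ Lipschitz and $\int L_\psi\,dM>s\chi$. To do so, take a small $\varepsilon>0$ and approximate the bounded functions $\log((1-\varepsilon)q_i+\varepsilon p_i)$ by Lipschitz functions $\alpha_i$, in $L^1$ of the law of $(g,Y)$. Then set $\psi_i=e^{\alpha_i}/\sum_je^{\alpha_j}$.

The continuous function $L_\psi+s\log r_{\omega_1}$ has positive integral. By Lemma 3, for a.e. $\omega$ its Birkhoff sums are bounded below, uniformly in $g$ and $n$. By (4), there are therefore a constant $C_1$ and a set $\Omega_0$ with $\mathbb P(\Omega_0)>1-\eta$ such that

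$$p_{\omega|n}\le C_1\,r_{\omega|n}^{\,s}\,\psi_{\omega|n}(g,Y(g,\omega))\qquad(\omega\in\Omega_0,\ g\in G,\ n\ge0).$$

Fix $g,y,r$. Suppose that $u\in\mathcal C(r)$ is a prefix of some $\omega\in\Omega_0$ with $|Y(g,\omega)-y|\le r$. By the Lipschitz property,

$$\big|\log\psi_u(g,Y(g,\omega))-\log\psi_u(g,y)\big|\le C_2\sum_{j<|u|}\frac r{r_{u|j}}\le\frac{C_2}{1-\max_ir_i}.$$

Hence $p_u\le Cr^s\psi_u(g,y)$. Summing over all such $u$ and using (3) proves the estimate.

If $\mu_g(E)>\eta$, then the image of $\mathbb P|_{\Omega_0}$ under $Y(g,\cdot)$ gives $E$ positive mass. So $\dim_HE\ge s$ by the mass distribution principle. As $s$ and $\eta$ are arbitrary, $\dim\mu_g\ge\phi(W)$.

**(b)** Now take $\psi=q$. Let $\mu_{g,u}=S_{g,u}\mu_{gh_u}$ be the law of $Y(g,\cdot)$ conditioned on $[u]$. For a.e. $g$ and all words $u$,

$$q_u(g,\cdot)\,\mu_g=p_u\,\mu_{g,u}.\tag{5}$$

For single letters this is the definition of $q$. The induction step uses the single-letter case at $gh_u$:

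$$q_{ui}(g,\cdot)\,\mu_g=p_u\,S_{g,u}\big(q_i(gh_u,\cdot)\,\mu_{gh_u}\big)=p_up_i\,S_{g,u}\mu_{gh_u,i}=p_{ui}\,\mu_{g,ui}.$$

The measure $\mu_{g,u}$ is carried by $K_{g,u}=P_Wgf_u(K)$. So (5) gives $\int (p_u/q_u)\,d\mu_{g,u}\le\mu_g(K_{g,u})$. Consequently

$$R_n=\frac{p_{\omega|n}}{q_{\omega|n}(g,Y)\;\mu_g(K_{g,\omega|n})}$$

has expectation at most $1$. By Markov's inequality and Borel–Cantelli, almost surely $R_n\le n^2$ for all large $n$. By (4) and Birkhoff's theorem, almost surely

$$\mu_g(K_{g,\omega|n})\ge e^{-n\chi\phi(W)-o(n)}.$$

The set $K_{g,\omega|n}$ contains $Y$ and has diameter at most $e^{-n\chi+o(n)}$. So the upper local dimension of $\mu_g$ at $Y$ is at most $\phi(W)$. ∎

## 4. The drift lemma

**Lemma 5.** *If $W$ is not $G^\circ$-invariant, then at least one of the following holds.*

(i) *There is a subspace $W'\subsetneq W$ with $\phi(W')=\phi(W)$.*

(ii) *There is a subspace $W''\supset W$ with $\dim W''=\dim W+1$ and $\phi(W'')\le\phi(W)-1$.*

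*Proof.* Keep the notation of Section 3. Choose $A$ in the Lie algebra of $G$ with $AW\not\subset W$, and let
$$W'=\{x\in W:Ax\in W\}\subsetneq W.$$

Let $(g,\omega)$ have law $M$, and let $\omega'$ be a conditionally independent copy of $\omega$ given $(g,Y)$. Then $(g,\omega')$ also has law $M$, and almost surely

$$w:=gX(\omega')-gX(\omega)\in W.$$

Suppose first that $w\in W'$ almost surely. Then $P_{W'}gX$ equals a conditionally independent copy of itself, so it is almost surely a function of $(g,Y)$. Conversely, $Y$ is a function of $P_{W'}gX$. The conditional entropies defining $\phi(W')$ and $\phi(W)$ therefore agree, and (i) holds.

Otherwise, the law of $P_WAw$ has a point $v\ne0$ in its support. Rescale $A$ so that $|v|=1$, and put $W''=W+\mathbb Rv$. Suppose that (ii) fails for this $W''$. Then we can choose $a$ and $s$ with

$$\phi(W)<a<s+1,\qquad s<\phi(W'').$$

Put $c=1-\phi(W)/a>0$. Let $\Omega_0$ be the set given by Proposition 4(a) for $W''$, $s$ and $\eta=c/2$.

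Let $b$ be a large integer, to be fixed in Step 2. Let $\mathcal D_n$ be the grid of $b$-adic cubes of side $\delta_n=b^{-n}$ in $W^\perp$. Call $D\in\mathcal D_{n+1}$ *heavy for $g$* if $\mu_g(D)>b^{-a}\mu_g(\widehat D)$, where $\widehat D\in\mathcal D_n$ is its parent. Each cube has at most $b^a$ heavy children.

Let $E_n(g)$ be the union of the heavy cubes in $\mathcal D_{n+1}$, and $E_n^+(g)$ its closed $2\delta_n/b$-neighbourhood. Define

$$\kappa_n(g,\omega)=\frac1{\delta_n}\operatorname{Leb}\{t\in[0,\delta_n]:Y(g,\omega)+tv\in E_n^+(g)\}.$$

We show that $Y$ is often in a heavy cube, that $Y+tv$ is less often near one, and that a small rotation makes these two facts contradictory.

**Step 1.** *For every probability measure $M'\ll M$,*

$$\limsup_n M'\{Y\in E_n(g)\}\ge c.$$

Let $D_\ell(y)$ be the cube of $\mathcal D_\ell$ containing $y$. The cubes $D\in\mathcal D_\ell$ with $\mu_g(D)<\ell^{-2}\mu_g(3D)$ have total mass at most $3^d\ell^{-2}$. Also $3D_\ell(y)\supset B(y,\delta_\ell)$. So Borel–Cantelli and Proposition 4(b) give, $M$-almost surely,

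$$\mu_g(D_\ell(Y))\ge b^{-\ell\phi(W)-o(\ell)}.$$

If $Y\notin E_n(g)$ for $j$ of the indices $0\le n<\ell$, then $\mu_g(D_\ell(Y))\le b^{-aj}$. Hence $j\le(1-c)\ell+o(\ell)$. Thus $\{n:Y\in E_n(g)\}$ has lower density at least $c$, almost surely for $M$ and so for $M'$. Fatou's lemma gives the claim.

**Step 2.** *If $b$ is large enough, then for every probability measure $M'\ll M$,*

$$\limsup_n\int\kappa_n\,dM'\le 3c/4.$$

Fix $g$, $n\ge1$ and $u\in\mathcal C(\delta_n)$. Implied constants below do not depend on $b,n,g,u$.

The points $Y(g,u\omega)+tv$, for $\omega\in\Omega$ and $0\le t\le\delta_n$, lie in one ball of radius $O(\delta_n)$. Within it, $E_n^+(g)$ is covered by $O(b^a)$ balls $B$ of radius $O(\delta_n/b)$.

Fix such a ball $B$. For each $\omega$, the proportion of $t\in[0,\delta_n]$ with $Y(g,u\omega)+tv\in B$ is $O(1/b)$. Since $P_{W''}v=0$, this proportion is zero unless $P_{W''}Y(g,u\omega)\in P_{W''}B$. By (2), that condition places $P_{W''}gh_uX(\omega)$ in a fixed ball of radius $O(1/b)$. For large $b$, the set of $\omega\in\Omega_0$ for which this happens has probability $O(b^{-s})$.

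Summing over $B$, and using $\kappa_n\le1$ when $\omega\notin\Omega_0$, we get

$$\int\kappa_n(g,u\omega)\,d\mathbb P(\omega)\le \frac c2+O(b^{a-1-s}).$$

Since $a<s+1$, we can fix $b$ so that the right side is at most $3c/4$.

If $dM'/dM$ depends only on $g$ and finitely many letters of $\omega$, then for large $n$ it is constant on each set $\{g\}\times[u]$ with $u\in\mathcal C(\delta_n)$. In that case $\int\kappa_n\,dM'\le3c/4$. Every probability density is an $L^1$ limit of such densities, and $0\le\kappa_n\le1$. The claim follows.

**Step 3.** Condition the triple $(g,\omega,\omega')$ on the event $|P_WAw-v|<1/b$, which has positive probability. Let $M_1$ and $M_2$ be the resulting laws of $(g,\omega)$ and $(g,\omega')$. Both are absolutely continuous with respect to $M$.

Let $\tau_t(g,\omega)=(e^{tA}g,\omega)$. By continuity of translation in $L^1(M)$,

$$\tau_tM_j\to M_j\quad\text{in total variation as }t\to0\qquad(j=1,2).\tag{6}$$

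Since $P_Ww=0$ and $|w|\le\operatorname{diam}K$,

$$Y(e^{tA}g,\omega')-Y(e^{tA}g,\omega)=P_We^{tA}w=tP_WAw+O(t^2).$$

On our event, for large $n$ and all $0\le t\le\delta_n$, this vector is within $2\delta_n/b$ of $tv$. So $Y(e^{tA}g,\omega')\in E_n(e^{tA}g)$ implies $Y(e^{tA}g,\omega)+tv\in E_n^+(e^{tA}g)$. Therefore

$$(\tau_tM_2)\{Y\in E_n(g)\}\le(\tau_tM_1)\{Y+tv\in E_n^+(g)\}.$$

By (6), we may remove $\tau_t$ from both sides at a cost of $o(1)$ as $n\to\infty$, uniformly in $t\in[0,\delta_n]$. Averaging over $t$ gives

$$M_2\{Y\in E_n(g)\}\le\int\kappa_n\,dM_1+o(1).$$

Steps 1 and 2 now give $c\le3c/4$, a contradiction. Hence (ii) holds. ∎

## 5. Proofs of the theorems

**Proof of Theorem 2.** Let $N=\ker\pi$, so that $\pi=P_N$. Apply (1) to $g\nu$ for a typical $g$. By Proposition 4,

$$\phi(N)\le\phi(U)+\dim\pi U\qquad\text{for every subspace }U.\tag{7}$$

Call $U$ *tight* if equality holds. The subspace $N$ is tight. Among the tight subspaces with $\dim\pi U$ largest, choose one, $W$, of smallest dimension.

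We claim that $W$ is $G^\circ$-invariant. If not, Lemma 5 applies.

- In case (i), $\phi(W')=\phi(W)$ and $\dim\pi W'\le\dim\pi W$. By (7), $W'$ is tight and $\dim\pi W'=\dim\pi W$. This contradicts the minimality of $\dim W$.
- In case (ii), $\phi(W'')\le\phi(W)-1$ and $\dim\pi W''\le\dim\pi W+1$. By (7), $W''$ is tight and $\dim\pi W''=\dim\pi W+1$. This contradicts the maximality of $\dim\pi W$.

This proves the claim.

If $U$ is any $G^\circ$-invariant subspace, then $P_Ug\nu=gP_U\nu$ for $g\in G^\circ$. Since $\lambda(G^\circ)>0$, Proposition 4 shows that $P_U\nu$ is exact dimensional, of dimension $\phi(U)$. Now Proposition 4(a) at the identity, together with (1), gives

$$\phi(N)\le\dim\pi\nu\le\overline{\dim}\,\pi\nu\le\phi(W)+\dim\pi W=\phi(N).$$

So $\pi\nu$ is exact dimensional, of dimension $\phi(N)$. The formula follows from (7), with the minimum attained at $W$. ∎

**Proof of Theorem 1.** It suffices to show that

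$$\dim\pi U=\min\{k,\dim U\}\qquad\text{for every $G^\circ$-invariant }U.\tag{8}$$

Indeed, each term of the minimum in Theorem 2 is then either at least $k$, or equal to $\dim P_U\nu+\dim U$. The latter is at least $\dim\nu$, by (1) for the identity map. The subspaces $U=\mathbb R^d$ and $U=0$ give the values $k$ and $\dim\nu$.

Replacing $\gamma$ by $g\gamma$ for a suitable $g\in G$, we may assume that some $V_\theta$ equals $V$. The orbit $G\cdot V$ is a finite disjoint union of compact $G^\circ$-orbits. By continuity, every $V_\theta$ therefore lies in $G^\circ\cdot V$. So the orthogonal projection $\pi_\theta$ onto $V_\theta$ satisfies $\dim\pi_\theta U=\dim\pi U$.

Let $l=\min\{k,\dim U\}$; we may assume $l\ge1$. Choose independent vectors $e_1,\dots,e_l\in U$, and define $\xi=(\xi_1,\dots,\xi_l)$ by $\xi_i(\theta)=\langle\gamma'(\theta),e_i\rangle$. The functions $\xi_i$ are linearly independent on every open subinterval, because a vector orthogonal to $\gamma'$ there is orthogonal to $\gamma',\dots,\gamma^{(d)}$.

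Let $j$ be the largest integer such that the vectors $\xi,\xi',\dots,\xi^{(j-1)}$ are independent at some point, and hence on an open interval $J$. On $J$, the vector $\xi^{(j)}$ is a linear combination of them with continuous coefficients. Thus the $l$ independent functions $\xi_i$ solve one homogeneous linear differential equation of order $j$. This forces $j=l$.

So for $\theta\in J$ the matrix $\big(\langle\gamma^{(n)}(\theta),e_i\rangle\big)_{1\le n,i\le l}$ is invertible. Hence $\pi_\theta$ is injective on $\operatorname{span}\{e_1,\dots,e_l\}$, which proves (8). ∎

### Further consequences

1. If $G^\circ$ acts irreducibly on $\mathbb R^d$, then (8) is trivial. So *every* orthogonal projection $\pi$ satisfies $\dim\pi\nu=\min\{\operatorname{rank}\pi,\dim\nu\}$.

2. For any $\nu$ and $\pi$, the dimension of $\pi g\nu$ is the same for *all* $g\in G$. Indeed, $\pi g=gP_{g^{-1}N}$, so $\dim\pi g\nu=\phi(g^{-1}N)$. This equals $\phi(N)$ by invariance of Haar measure. This answers the question in [AS, Remark 4.2].

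3. Suppose $d=4$ and $G\supset SO(2)\times SO(2)$. The only possible non-trivial $G^\circ$-invariant subspaces are $\mathbb R^2\times0$ and $0\times\mathbb R^2$. So (8), and hence dimension preservation, holds for the open dense set of rank-two projections that are injective on both. This answers the question at the end of [AS, §1.2].

## References

Statement numbers for [AS] and [FJ] refer to the arXiv versions.

[Aff] *Dimension of affine iterated function systems on $\mathbb R^d$*, preprint, arXiv:2610.15485.

[ARW] A. Algom, F. Rodriguez Hertz, Z. Wang, *Smooth projections of self-similar measures*, arXiv:2607.15635.

[AS] A. Algom, P. Shmerkin, *On the dimension of orthogonal projections of self-similar measures*, J. London Math. Soc. 112 (2025), e70245; arXiv:2407.16262.

[BDG] J. Bourgain, C. Demeter, L. Guth, *Proof of the main conjecture in Vinogradov's mean value theorem for degrees higher than three*, Ann. of Math. 184 (2016).

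[BQ] Y. Benoist, J.-F. Quint, *Mesures stationnaires et fermés invariants des espaces homogènes*, Ann. of Math. 174 (2011).

[F] D.-J. Feng, *Dimension of invariant measures for affine iterated function systems*, Duke Math. J. 172 (2023).

[Fa] K. Falconer, *Techniques in Fractal Geometry*, Wiley, 1997.

[FH] D.-J. Feng, H. Hu, *Dimension theory of iterated function systems*, Comm. Pure Appl. Math. 62 (2009).

[FJ] K. Falconer, X. Jin, *Exact dimensionality and projections of random self-similar measures and sets*, J. London Math. Soc. 90 (2014); arXiv:1212.1345.

[GGW] S. Gan, S. Guo, H. Wang, *A restricted projection problem for fractal sets in $\mathbb R^n$*, Camb. J. Math. 12 (2024).

[H] M. Hochman, *On self-similar sets with overlaps and inverse theorems for entropy in $\mathbb R^d$*, arXiv:1503.09043.

[HS] M. Hochman, P. Shmerkin, *Local entropy averages and projections of fractal measures*, Ann. of Math. 175 (2012).

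[JS] X. Jin, T. Sahlsten, *Absolute continuity of projections and dimension conservation for self-similar sets and measures*, arXiv:2609.29301.

[KLT] N. Katz, I. Łaba, T. Tao, *An improved bound on the Minkowski dimension of Besicovitch sets in $\mathbb R^3$*, Ann. of Math. 152 (2000).

[PS] Y. Peres, P. Shmerkin, *Resonance between Cantor sets*, Ergodic Theory Dynam. Systems 29 (2009).
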